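\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hilb}[2]{\mathrm{Hilb}^{#1}(#2)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Etop}{E^{\mathrm{top}}}
\DeclareMathOperator*{\hocolim}{hocolim}
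\DeclareMathOperator{\cofib}{cofib}

\begin{document}
\title[Diffeomorphism type of Hilbert schemes of points]{On the diffeomorphism type of Hilbert schemes of points on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a simply connected smooth projective surface with $p_g>0$ or $K_X^2<0$, and let $n\ge 2$. We show that the smooth manifold $\Hilb{n}{X}$ determines, and is determined by, three integers: $c_1^2(X)$, $c_2(X)$ and the divisibility of $K_X$. Thus the Hilbert scheme forgets the smooth structure of $X$. For an arbitrary surface, we show that the homotopy types of $\Hilb{n}{X}$ and of the universal family $Z^n$ depend only on the topological four-manifold $X$ with its almost complex structure.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective surface over $\C$. By Fogarty \cite{Fog}, the Hilbert scheme $\Hilb{n}{X}$ of $n$ points is a projective manifold of dimension $2n$. It is usually studied by induction on $n$, through the universal family $Z^n=Z^n(X)$ and the incidence Hilbert scheme:
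\begin{equation}\label{tower}
\Hilb{n,n-1}{X}\xrightarrow{\ \psi\ }Z^n(X)\xrightarrow{\ \pi\ }\Hilb{n}{X}.
\end{equation}
Song \cite{Song} proved that $Z^n$ has rational singularities and computed their multiplicities. Such local properties of \eqref{tower} are the same for all surfaces. The basic global question is how much of $X$ these spaces remember.

The known answers suggest that it is not much. The Betti numbers of $\Hilb{n}{X}$ depend only on those of $X$ \cite{Got}, its complex cobordism class only on $c_1^2(X)$ and $c_2(X)$ \cite{EGL}, and its rational cohomology ring only on $H^*(X,\mathbb{Q})$ and $K_X$ \cite{Lehn,LQW}. Voisin \cite{Voi} constructed a Hilbert scheme for every almost complex four-manifold, which shows that the diffeomorphism type of $\Hilb{n}{X}$ depends only on the \emph{smooth} manifold $X$ and the homotopy class of its almost complex structure; see also Grivaux \cite{Gri}. These results leave open whether $\Hilb{n}{X}$ can detect the smooth structure of $X$, and they do not classify the manifolds $\Hilb{n}{X}$.

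For $X$ simply connected, let $d(X)$ be the divisibility of $K_X$ in $H^2(X,\Z)$, with $d(X)=0$ if $K_X=0$. We prove

\begin{theorem}\label{main}
Let $X$ and $Y$ be simply connected smooth projective surfaces, and assume that $p_g(X)>0$ or $K_X^2<0$. For each $n\ge 2$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\Hilb{n}{X}$ and $\Hilb{n}{Y}$ are diffeomorphic.
\item[(ii)] $\Hilb{n}{X}$ and $\Hilb{n}{Y}$ have isomorphic integral cohomology rings.
\item[(iii)] $c_1^2(X)=c_1^2(Y)$, $c_2(X)=c_2(Y)$ and $d(X)=d(Y)$.
\end{enumerate}
When they hold, the diffeomorphism can be chosen to preserve orientations and Chern classes. Moreover $\Hilb{n,n-1}{X}$ and $\Hilb{n,n-1}{Y}$ are then diffeomorphic, and $Z^n(X)$ and $Z^n(Y)$ are homotopy equivalent.
\end{theorem}

For $n=1$ the implication (iii)$\Rightarrow$(i) is false, by the work of Donaldson and of Friedman and Morgan. The surfaces left out of the theorem have $p_g=0$ and $b_2\le 10$. For them we classify up to an ambiguity of two; see Remark \ref{rest}. Every non-minimal surface has $d=1$, so examples are plentiful.

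\begin{corollary}\label{cor}
Let $X$ be the blow-up of $\PP^2$ at ten points. Let $Y$ be the blow-up of a Dolgachev surface at one point, or of the Barlow surface at two points. Then $\Hilb{n}{Y}$ is diffeomorphic to the rational variety $\Hilb{n}{X}$ for all $n\ge2$. These surfaces $Y$ have infinitely many diffeomorphism types, and in the Barlow case $\Hilb{n}{Y}$ is of general type.
\end{corollary}

In the opposite direction, Oguiso and Peternell \cite[\S 9]{OP} considered an elliptic surface $W$ of Kodaira dimension one that is homeomorphic to a K3 surface, and raised the possibility that $\Hilb{n}{W}$ is homeomorphic to the Hilbert scheme of the K3 surface. Since $d(W)\neq0$, Theorem \ref{main} rules this out for every $n\geq 2$.

The main step holds for all surfaces. A complex structure on $X$ lifts the topological tangent bundle from $B\Top(4)$ to $BU(2)$. We call a homeomorphism \emph{almost complex} if it preserves the homotopy class of this lift (Definition \ref{ac}).

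\begin{theorem}\label{invariance}
An almost complex homeomorphism $X\to Y$ of smooth projective surfaces induces homotopy equivalences between the corresponding terms of \eqref{tower}, commuting with $\psi$ and $\pi$ up to homotopy. On $\Hilb{n}{X}$ and $\Hilb{n,n-1}{X}$ these equivalences preserve the orientation and the complex tangent bundle, and have trivial smooth normal invariant. If $X$ is simply connected and $n\ge2$, both are homotopic to diffeomorphisms.
\end{theorem}

A homeomorphism does not act on non-reduced subschemes, so the equivalences must be built indirectly. We write $\Hilb{n}{X}$ as a homotopy colimit over holomorphically embedded balls, in the manner of factorization homology \cite{AF,Lur}. That the spaces of embedded balls in a four-manifold are insensitive to its smooth structure is an idea of Knudsen and Kupers \cite{KK}, which we adapt to holomorphic embeddings. To pass from homotopy equivalence to diffeomorphism, we apply the same colimit formula to the space of pairs of points of $\Hilb{n}{X}$, and recover the Pontryagin--Thom class from it. Similar uses of two-point configuration spaces occur in embedding calculus, cf.~\cite{KrK}. Surgery then finishes the proof.

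\section{Preliminaries}

By a \emph{surface} we mean a smooth connected projective surface over $\C$, with its classical topology. A \emph{complex surface} is any complex manifold of dimension two, possibly open, disconnected or empty; its Hilbert scheme is the Douady space. An \emph{equivalence} of spaces is a weak homotopy equivalence.

The variety $\Hilb{n,n-1}{X}$ parametrizes pairs $\xi'\subset\xi$ of lengths $n-1$ and $n$. It is smooth \cite{Che} and birational to $\Hilb{n-1}{X}\times X$. A class $\alpha\in H^2(X,\Z)$ gives a class $\sum\alpha_i$ on $X^n$, which descends to $\Sym^nX$. We denote its pullback to $\Hilb{n}{X}$ by $\alpha$ again. Put $\delta=-c_1(\pi_*\mathcal{O}_{Z^n})$, so that $2\delta$ is the divisor of non-reduced subschemes.

\begin{lemma}\label{H2}
If $X$ is simply connected and $n\ge2$, then $\Hilb{n}{X}$ and $\Hilb{n,n-1}{X}$ are simply connected, and $H^2(\Hilb{n}{X},\Z)=H^2(X,\Z)\oplus\Z\delta$.
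\end{lemma}

\begin{proof}
The first assertion follows from \cite[\S6]{Bea} and the birational invariance of $\pi_1$. So $H^2$ is torsion free, and its rank is $b_2(X)+1$ by \cite{Got}. Consider the cycles obtained by moving one point along a $2$-cycle of $X$ while the others stay fixed, and the line obtained by varying the direction of a double point. They pair unimodularly with $H^2(X,\Z)\oplus\Z\delta$.
\end{proof}

We use the following results on four-manifolds and lattices. Here $\Top(4)$ is the homeomorphism group of $\R^4$.

\begin{proposition}\label{facts}\hfill
\begin{enumerate}
\item \textup{(Freedman \cite[10.1]{FQ})} A unimodular lattice that is odd, or even with signature divisible by $16$, is the intersection form of a closed simply connected topological four-manifold with zero Kirby--Siebenmann invariant. Every isometry between the forms of two such manifolds is induced by an orientation preserving homeomorphism.
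\item \textup{(\cite[8.7A]{FQ}, \cite{KS})} For $i\le4$, $\pi_i(\Top(4)/O(4))$ is $\Z/2$ if $i=3$ and is trivial otherwise.
\item \textup{(Wall \cite{Wall})} In a unimodular lattice with $b^+,b^-\ge2$, two primitive vectors of the same square, both characteristic or both not, differ by an isometry.
\item \textup{(Wu, see \cite[\S1.4]{GS})} On a closed simply connected oriented smooth four-manifold, every characteristic class $c\in H^2$ with $c^2=2\chi+3\sigma$ is the first Chern class of an almost complex structure.
\item \textup{(Donaldson \cite[\S3]{Don})} An almost complex structure on a closed simply connected smooth four-manifold determines an orientation of the maximal positive subspaces of $H^2(-,\R)$. This orientation is natural for diffeomorphisms and depends only on the homotopy class of the structure.
\end{enumerate}
\end{proposition}

Let $B\subset\C^2$ be the open unit ball and $B_k$ the disjoint union of $k\geq0$ copies of $B$. For a topological four-manifold $X$, let $\Etop_X(B_k)$ be the space of topological open embeddings $B_k\to X$. For a complex surface $X$, let $E_X(B_k)$ be the subspace of holomorphic ones. We use the compact-open topology.

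Evaluation at the centre, $\Etop_X(B)\to X$, is a fibre bundle. Its fibre is equivalent to $\Top(4)$ by Kister's theorem \cite{Kis}. The group $U(2)$ acts on $B$, and the homotopy orbit space
\[
\Tw(X):=\Etop_X(B)_{hU(2)}\longrightarrow X
\]
is a bundle with fibre $\Top(4)/U(2)$. A section of it is a lift of the topological tangent bundle to $BU(2)$, and has an orientation and a first Chern class.

If $X$ is smooth, the same construction with smooth embeddings gives a bundle $\Tw^{\mathrm{sm}}(X)$, equivalent to the bundle of complex structures on the tangent spaces. The natural map $\Tw^{\mathrm{sm}}(X)\to\Tw(X)$ has homotopy fibre $\Omega(\Top(4)/O(4))$. In particular a complex structure on $X$ gives a homotopy class $j_X$ of sections of $\Tw(X)$.

\begin{definition}\label{ac}
A homeomorphism $f:X\to Y$ of complex surfaces is \emph{almost complex} if $f^*j_Y=j_X$.
\end{definition}

Let $\Conf_k(X)\subset X^k$ be the ordered configuration space. Let $F_k(X)$ be the space of such configurations with a complex tangent frame at each point.

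\begin{lemma}\label{balls}\hfill
\begin{enumerate}
\item For a complex surface $X$, the map $E_X(B_k)\to F_k(X)$ taking $1$-jets at the centres is an equivalence.
\item For a topological four-manifold $X$, the inclusion
\[
\Etop_X(B_k)\to \Conf_k(X)\times_{X^k}\Etop_X(B)^k
\]
is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Precomposition with $z\mapsto\epsilon z$ is homotopic to the identity on all these spaces. A compact family of balls with distinct centres becomes a family of disjoint balls when $\epsilon$ is small. This proves (2).

For (1), choose holomorphic charts $\varphi_a$ and a subordinate partition of unity $\rho_a$, and put
\[
\log_x(y)=\sum_a\rho_a(x)\,(d\varphi_a)_x^{-1}\big(\varphi_a(y)-\varphi_a(x)\big)\in T_xX
\]
for $y$ near $x$. This is holomorphic in $y$, with derivative the identity at $x$. Let $\exp_x$ be its local inverse. For small $\epsilon$, a compact family of framed configurations $(x_i,\xi_i)$ gives the family of embeddings $z\mapsto\exp_{x_i}(\epsilon\xi_iz)$. Conversely, given a compact family of embeddings $(e_i)$ with centres $x_i$, the maps
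\[
z\mapsto \exp_{x_i}\big(s^{-1}\log_{x_i}e_i(s\epsilon z)\big),\qquad 0\le s\le1,
\]
are embeddings of $B_k$ for small $\epsilon$. They deform $e_i(\epsilon z)$ to an embedding of the previous kind without changing the $1$-jets. Hence the relative homotopy groups of the map in (1) vanish.
\end{proof}

Let $\cM$ be the topological category of complex surfaces and holomorphic open embeddings.

\begin{definition}
A continuous functor $\Phi$ from $\cM$ to spaces is \emph{local} if, for every $X$,
\begin{enumerate}
\item $\Phi(U)\to\Phi(X)$ is an open embedding for every open $U\subset X$;
\item for each $y\in\Phi(X)$ there is a finite set $A\subset X$ such that $y\in\Phi(U)$ if and only if $A\subset U$.
\end{enumerate}
\end{definition}

Constant functors, $F_k$ and the three terms of \eqref{tower} are local. To see continuity for Hilbert schemes, note that in local coordinates a subscheme is a pair of commuting matrices with a cyclic vector, and an embedding acts on it by the holomorphic functional calculus.

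\section{Proofs}

We first prove Theorem \ref{main} assuming Theorem \ref{invariance}. Write $H$ for the hyperbolic plane and $I_{a,b}$ for the diagonal unimodular lattice of signature $(a,b)$.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (i) implies (ii). Assume (iii). By Noether's formula $p_g(X)=p_g(Y)$, so $Y$ satisfies the same hypothesis as $X$. Put $L=H^2(X,\Z)$ and $K=K_X$.

\medskip
\textbf{Claim A}: The pair $(L,K)$ is determined up to isometry by $c_1^2$, $c_2$ and $d$. The lattice $K^\perp$ contains a copy of $H$, and $b_2(X)\ge5$.

\begin{proof}[Proof of Claim A]
The Chern numbers determine $b^+$ and $b^-$, since
\[
K^2=4+5b^+-b^-,\qquad c_2=2+b^++b^-.
\]
As $K$ is characteristic, $L$ is even exactly when $d$ is even.

Suppose $p_g>0$, so that $b^+\ge3$. If $b^-\le1$, then $K^2>0$ and $X$ is of general type. The Bogomolov--Miyaoka--Yau inequality $K^2\le3c_2$ reads $b^+\le1+2b^-$, so equality holds. Then $X$ is a ball quotient, which is not simply connected. Hence $b^-\ge2$.

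The classification of indefinite unimodular lattices now gives $L\simeq H\oplus H\oplus L''$. If $K=0$ we are done. Otherwise write $K=dx$ with $x$ primitive.

If $d$ is even, then $L$ is even and $x^2=2k$ for some $k$. By Proposition \ref{facts}(3) we may take $x=(0,0)\oplus(1,k)\oplus0$.

If $d$ is odd, we may take $L''=I_{b^+-2,\,b^--2}\ne0$. The vector $x$ is characteristic, so $x^2=\sigma+8k$ for some $k$. By Proposition \ref{facts}(3) we may take $x=(0,0)\oplus(2,2k)\oplus(1,\dots,1)$. In both cases the first copy of $H$ is orthogonal to $K$.

Suppose now that $p_g=0$ and $K^2=-r<0$. A minimal model of $X$ has $K^2\ge0$, so $X$ is obtained by $r-1$ blow-ups from a surface $X_1$ with $K_{X_1}^2=-1$. The lattice $K_{X_1}^\perp$ is even and unimodular of signature $(1,9)$, hence isometric to $H\oplus E_8(-1)$. Thus $L\simeq H\oplus E_8(-1)\oplus I_{0,r}$, with $K=0\oplus0\oplus(1,\dots,1)$.
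\end{proof}

By Claim A and Proposition \ref{facts}(1), there is an orientation preserving homeomorphism $f:X\to Y$ with $f^*K_Y=K_X$. It need not be almost complex, and we now correct it. From here on all sections of $\Tw(X)$ induce the given orientation, so the relevant fibre is $F=\Top^+(4)/U(2)$.

The map $S^2=SO(4)/U(2)\to F$ has homotopy fibre $\Omega(\Top(4)/O(4))$. By Proposition \ref{facts}(2), this homotopy fibre has
\begin{equation}\label{fibre}
\pi_0=\pi_1=\pi_3=0,\qquad \pi_2=\Z/2.
\end{equation}
So $F$ is simply connected, and $\pi_4(S^2)=\Z/2\to\pi_4(F)$ is onto. For a section $s$, let $s'$ be obtained by modifying $s$ on a small ball by the generator of $\pi_4(F)$. This operation is well defined on homotopy classes, and $s''=s$.

\medskip
\textbf{Claim B}: Every section of $\Tw(X)$ with the same first Chern class as $s$ is homotopic to $s$ or to $s'$.

\begin{proof}[Proof of Claim B]
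By \eqref{fibre}, the only obstruction to deforming a section into $\Tw^{\mathrm{sm}}(X)$ lies in $H^3(X,\Z/2)=0$. So it suffices to compare two almost complex structures, that is, two sections of an $S^2$-bundle.

Twice their primary difference class is, up to sign, the difference of their first Chern classes. As $L$ is torsion free, the primary difference vanishes. The complement of a ball in $X$ is equivalent to a wedge of $2$-spheres, so the sections are homotopic there. They therefore differ by an element of $\pi_4(S^2)$.
\end{proof}

\textbf{Claim C}: Let $s$ be a section with $c_1(s)=-K$. There is an orientation preserving homeomorphism $g$ of $X$ with $g^*s\simeq s'$.

\begin{proof}[Proof of Claim C]
The use of Donaldson's orientation here follows \cite{CLO}. By Claim A we have $L=H\oplus L'$ with $K\in L'$. If $L'$ is even, its signature is divisible by $16$ by Rokhlin's theorem. So Proposition \ref{facts}(1) gives a homeomorphism $X\cong (S^2\times S^2)\#X_0$ inducing this splitting.

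Let $N\subset X$ be the complement of an open ball in $S^2\times S^2$, with its standard smooth structure. Then $K|_N=0$. The product of two reflections of $S^2$ is isotopic to a diffeomorphism fixing a ball pointwise. This gives a diffeomorphism $g$ of $N$ that is the identity near $\partial N$ and acts as $-1$ on $H^2(N)$. Extend $g$ to $X$ by the identity.

Since $N\simeq S^2\vee S^2$, by \eqref{fibre} we may assume that $s|_N$ comes from an almost complex structure $J$ on $N$. It has $c_1(J)=0$. The structures $J$ and $g^*J$ agree near $\partial N$. Their primary difference lies in $H^2(N,\partial N)\cong H^2(N)$, and it vanishes because both have $c_1=0$. Also $H^3(N,\partial N)=0$. So, relative to $\partial N$, the structure $g^*J$ is homotopic either to $J$ or to the modification of $J$ by the generator of $\pi_4(S^2)$. In the second case $g^*s\simeq s'$, as required.

We exclude the first case by placing $N$ in the smooth manifold
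\[
V=(S^2\times S^2)\#\C\PP^2\#\C\PP^2 .
\]
Here $2\chi+3\sigma=18$. By Proposition \ref{facts}(4), $V$ has an almost complex structure $J_V$ with $c_1=(0,0,3,3)$. Its restriction to $N$ has $c_1=0$, so after a homotopy it equals $J$. Extend $g$ to $V$ by the identity. In the first case we would get $g^*J_V\simeq J_V$. But $g$ acts on a maximal positive subspace of $H^2(V,\R)$ as $\mathrm{diag}(-1,1,1)$. This contradicts Proposition \ref{facts}(5).
\end{proof}

Apply Claims B and C to $s=f^*j_Y$. They show that $f$ or $f\circ g$ is almost complex. Theorem \ref{invariance} now gives (i) and the last two sentences of Theorem \ref{main}.

\medskip
It remains to prove that (ii) implies (iii). We need one intersection number. It holds on any simply connected surface $X$ with $b_2\geq3$.

\medskip
\textbf{Claim D}: Let $\alpha,\beta\in H^2(X,\C)$ with $\beta^2=0$, and let $t\in\C$. Then
\begin{multline}\label{integral}
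\frac{2}{(n+1)!}\int_{\Hilb{n}{X}}(\alpha+t\delta)^{n+1}\beta^{n-1}\\
=(\alpha\cdot\beta)^{n-2}\Big[\big(\alpha^2-2(n-1)t^2\big)(\alpha\cdot\beta)+\frac{n-1}{3}\,t^3\,(K_X\cdot\beta)\Big].
\end{multline}

\begin{proof}[Proof of Claim D]
The lattice $H^2(X,\Z)$ is indefinite and unimodular of rank at least $3$, so its isotropic vectors are Zariski dense in the quadric $\beta^2=0$. We may therefore assume that $\beta$ is dual to an embedded oriented real surface with trivial normal bundle. Take parallel copies $\Sigma_1,\dots,\Sigma_{n-1}$ of it, with disjoint tubular neighbourhoods $V_k$.

Represent the $k$-th factor $\beta$ by a class supported on the subschemes meeting $\Sigma_k$. The product then has compact support in the open set $W$ of subschemes meeting every $V_k$. A subscheme in $W$ has at most one non-reduced point, and that point has length two. So $W$ is the quotient by $S_n$ of the blow-up of an open subset of $X^n$ along the pairwise diagonals, which are disjoint there. The class $\delta$ pulls back to the sum of the exceptional divisors.

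The pullback of $\beta^{n-1}$ is a sum of $n!$ terms permuted by $S_n$. Hence the integral equals
\[
\int_{\widehat V}\Big(\sum_{i=1}^n\alpha_i+t\sum_{k=1}^{n-1}E_k\Big)^{n+1}\beta_1\cdots\beta_{n-1}.
\]
Here $\widehat V$ is the blow-up of $V_1\times\dots\times V_{n-1}\times X$ along the disjoint loci $\Delta_k=\{x_k=x_n\}$, the $E_k$ are the exceptional divisors, and $\beta_k$ has compact support in $V_k$.

The classes $E_k$, $E_k^2$ and $E_k^3$ push forward to $0$, $-[\Delta_k]$ and $K_X\cap[\Delta_k]$. Higher powers contribute nothing after multiplication by $\beta_k$, for degree reasons. The term without any $E_k$ is $\frac{(n+1)!}{2}(\alpha\cdot\beta)^{n-1}\alpha^2$. Each of the $n-1$ divisors $E_k$ contributes
\[
-\binom{n+1}{2}t^2\cdot 2\,(n-1)!\,(\alpha\cdot\beta)^{n-1}
+\binom{n+1}{3}t^3\,(n-2)!\,(K_X\cdot\beta)(\alpha\cdot\beta)^{n-2}.
\]
Adding these terms gives \eqref{integral}.
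\end{proof}

Let $\Psi:H^*(\Hilb{n}{Y},\Z)\to H^*(\Hilb{n}{X},\Z)$ be an isomorphism of graded rings. By Lemma \ref{H2} the surfaces have the same second Betti number $b$. We use only that $b\ge4$. Put
\[
N_X=\{x\in H^2(\Hilb{n}{X},\C)\mid x^{n+1}=0\},\qquad Q_X=\{\alpha\in H^2(X,\C)\mid\alpha^2=0\}.
\]
Then $Q_X\subset N_X$, because $(\sum\alpha_i)^{n+1}=0$ on $X^n$ when $\alpha^2=0$.

Conversely, let $\alpha+t\delta\in N_X$. The right side of \eqref{integral} then vanishes for all $\beta\in Q_X$. The cone $Q_X$ is irreducible and spans $H^2(X,\C)$, so either $\alpha=0$ or
\[
\big(\alpha^2-2(n-1)t^2\big)\alpha+\frac{n-1}{3}t^3K_X=0.
\]
If $K_X\ne0$, this shows that
\[
Q_X\subset N_X\subset Q_X\cup(\C K_X+\C\delta).
\]
In that case $\dim N_X=b-1$, and $Q_X$ is the only component of $N_X$ of dimension greater than two.

If $K_X=0$, then $X$ is a K3 surface. In that case $N_X$ contains the Beauville--Bogomolov quadric $\alpha^2=2(n-1)t^2$, by the theorem of Verbitsky and Bogomolov \cite{Bog}, so $\dim N_X\ge b$. Since $\Psi(N_Y)=N_X$, either both surfaces are K3, and (iii) holds, or neither is.

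Assume that neither is. Then $\Psi(Q_Y)=Q_X$. By Lemma \ref{H2}, $\Psi$ restricts to an isomorphism $H^2(Y,\Z)\to H^2(X,\Z)$, which multiplies the intersection form by a sign $\eta$. Also $\Psi(\delta)=\theta\delta+\gamma$ with $\theta=\pm1$ and $\gamma\in H^2(X,\Z)$. Finally, $\Psi$ multiplies integrals by a sign $\varepsilon$. We compare the two instances of \eqref{integral} as polynomials in $t$.

The constant terms give $\eta^n=\varepsilon$. The linear terms give
\[
(n-1)(\gamma\cdot\beta)(\alpha\cdot\beta)^{n-2}\alpha^2+2(\alpha\cdot\beta)^{n-1}(\alpha\cdot\gamma)=0
\]
for all $\alpha\in H^2(X,\C)$ and $\beta\in Q_X$. Taking $\alpha\in Q_X$ general, we get $\gamma=0$. The quadratic terms now give $\eta^{n-1}=\varepsilon$, so $\eta=\varepsilon=1$. The cubic terms give $\Psi(K_Y)=\theta K_X$.

Thus $\theta\Psi$ is an isometry $H^2(Y,\Z)\to H^2(X,\Z)$ carrying $K_Y$ to $K_X$. This implies (iii).
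\end{proof}

\begin{remark}\label{rest}
Consider simply connected surfaces with $p_g=0$ and $K^2\geq0$. Claim B still holds. So each isometry class of pairs $(H^2(X,\Z),K_X)$ gives at most two diffeomorphism types of $\Hilb{n}{X}$ for $n\geq2$. When $b_2\ge4$, the proof above also shows that the cohomology ring of $\Hilb{n}{X}$ determines this isometry class. Claim C is not available, and we do not know whether two types can occur. For instance, we do not decide whether the Barlow surface itself and a del Pezzo surface of degree one have diffeomorphic Hilbert schemes.
\end{remark}

\begin{proof}[Proof of Theorem \ref{invariance}]
Let $\cB\subset\cM$ be the full subcategory on the objects $B_k$, $k\ge0$. We regard topological categories as $\infty$-categories, and write $\mathcal P(\cB)$ for the $\infty$-category of presheaves of spaces on $\cB$. Both $E_X$ and $\Etop_X$ are such presheaves, and there is a map $E_X\to\Etop_X$.

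\medskip
\textbf{Claim E}: An almost complex homeomorphism $f:X\to Y$ gives an equivalence $E_X\simeq E_Y$ in $\mathcal P(\cB)$.

\begin{proof}[Proof of Claim E]
Let $i:\cB_1\to\cB$ be the inclusion of the full subcategory on $B=B_1$. By Lemma \ref{balls}(1), the map $U(2)\to E_B(B)$ is an equivalence of topological monoids. Thus $\cB_1\simeq BU(2)$.

The presheaf $i^*E_{B_k}$ is a disjoint union of $k$ copies of the representable presheaf. So the right adjoint $i_*$ of $i^*$ satisfies $(i_*Q)(B_k)=Q(B)^k$. Consider the square
\[
\xymatrix{
E_X\ar[r]\ar[d]&i_*i^*E_X\ar[d]\\
\Etop_X\ar[r]&i_*i^*\Etop_X.}
\]
By Lemma \ref{balls}, both horizontal maps, evaluated on $B_k$, are homotopy pullbacks of $\Conf_k(X)\to X^k$. Hence the square is cartesian. It follows that $E_X$ is determined by the topological manifold $X$ together with the object $i^*E_X\to i^*\Etop_X$ of $\mathcal P(BU(2))_{/i^*\Etop_X}$.

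Taking homotopy orbits identifies this slice category with the $\infty$-category of spaces over $\Tw(X)$. By Lemma \ref{balls}(1), the projection $E_X(B)_{hU(2)}\to X$ is an equivalence. So our object corresponds to the section $j_X:X\to\Tw(X)$.

The homeomorphism $f$ identifies $\Etop_X$ with $\Etop_Y$. Under this identification, a homotopy from $j_X$ to $f^*j_Y$ is an equivalence between the objects of the slice category defined by $X$ and by $Y$. It therefore induces an equivalence of the two pullbacks.
\end{proof}

For a local functor $\Phi$, let $\Phi_!$ be the colimit preserving functor from $\mathcal P(\cB)$ to spaces that extends $\Phi|_{\cB}$. Thus $\Phi_!(E_X)$ is the colimit of the spaces $\Phi(B_k)$ over the $\infty$-category of embeddings $B_k\to X$. There is a map $\Phi_!(E_X)\to\Phi(X)$, natural in $\Phi$ and in $X$.

\medskip
\textbf{Claim F}: The map $\Phi_!(E_X)\to\Phi(X)$ is an equivalence.

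\begin{proof}[Proof of Claim F]
We use the following form of the Seifert--van Kampen theorem \cite[A.3.1]{Lur}. Let $U\mapsto T_U$ be a functor from a poset to the open subsets of a space $T$. Suppose that, for every $y\in T$, the subposet $\{U\mid y\in T_U\}$ is weakly contractible. Then $\hocolim_U T_U\to T$ is an equivalence.

Let $\cU$ be the poset of open subsets of $X$ that are biholomorphic to some $B_k$. For a finite set $A\subset X$, the members of $\cU$ containing $A$ form a nonempty codirected poset, which is weakly contractible. Hence
\begin{equation}\label{descent}
\hocolim_{U\in\cU}\Phi(U)\simeq\Phi(X)
\end{equation}
for every local $\Phi$. Applying this to the functors $F_k$ and using Lemma \ref{balls}(1), we get $\hocolim_{U\in\cU}E_U\simeq E_X$ in $\mathcal P(\cB)$. Each $E_U$ is representable, so $\Phi_!(E_U)\simeq\Phi(U)$. The claim now follows from \eqref{descent}, since $\Phi_!$ preserves colimits.
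\end{proof}

Claims E and F give equivalences
\begin{equation}\label{transport}
\Phi(X)\simeq\Phi_!(E_X)\simeq\Phi_!(E_Y)\simeq\Phi(Y),
\end{equation}
natural in $\Phi$. More precisely, any diagram of local functors yields an equivalence between the diagrams of its values on $X$ and on $Y$, and this equivalence is the identity on constant functors. Apply this to the diagram \eqref{tower}. Its terms are triangulable, so we obtain the first assertion of the theorem.

Now let $\Phi$ be $\Hilb{n}{-}$ or $\Hilb{n,n-1}{-}$. Put $M=\Phi(X)$ and $M'=\Phi(Y)$, and let $h:M\to M'$ be the equivalence \eqref{transport}. Write $M^{-T}$ for the Thom spectrum of the stable normal bundle of $M$, and $\rho_M\in\pi_0(M^{-T})$ for the Pontryagin--Thom class.

\medskip
\textbf{Claim G}: The map $h$ is covered by an isomorphism $TM\cong h^*TM'$ of complex vector bundles, such that the induced map $h^{-T}:M^{-T}\to M'^{-T}$ takes $\rho_M$ to $\rho_{M'}$.

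\begin{proof}[Proof of Claim G]
Let $P$ be any complex manifold of dimension $m=2n$. Let $\widetilde P$ be the real oriented blow-up of $P\times P$ along the diagonal. Identify the normal bundle of the diagonal with $TP$ by $(v,w)\mapsto v-w$, so that $\partial\widetilde P$ is the sphere bundle of $TP$.

Put $G=GL_m(\C)$ and $S=(\C^m\setminus0)/\R_{>0}$, and let $\Fr(P)$ be the complex frame bundle. We have a commutative diagram
\begin{equation}\label{diagram}
\vcenter{\xymatrix{
S_{hG}\ar[d]&(\Fr(P)\times S)_{hG}\ar[l]\ar[r]^-{\sim}\ar[d]&\partial\widetilde P\ar[r]\ar[d]&\widetilde P\ar[d]\\
BG&\Fr(P)_{hG}\ar[l]\ar[r]^-{\sim}&P\ar[r]^-{\Delta}&P\times P.}}
\end{equation}
We include in the diagram the two projections $p_1,p_2:P\times P\to P$, with the relations $p_i\Delta=\mathrm{id}$. The right square is a homotopy pushout. The bottom left part of the diagram classifies $TP$.

Regard the right square as a square over $P$ by means of $p_1$, and take the Thom spectra of the pullbacks of $-TP$. Let $\gamma$ be the universal bundle on $BG$, and $\mathbb S$ the sphere spectrum. We obtain a map
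\begin{align*}
e_P:\ P^{-T}\wedge P_+=(P\times P)^{-T}
&\longrightarrow\cofib\big(\widetilde P^{-T}\to(P\times P)^{-T}\big)\\
&\ \simeq\ \cofib\big(\partial\widetilde P^{-T}\to P^{-T}\big)\\
&\longrightarrow\cofib\big(S_{hG}^{-\gamma}\to BG^{-\gamma}\big)\simeq\Sigma^\infty BG_+\longrightarrow\mathbb S.
\end{align*}
By construction, $e_P$ depends only on the equivalence class of the diagram \eqref{diagram} relative to its left column.

When $P$ is compact, $e_P$ is the pairing of Atiyah duality \cite{Ati}, given by collapsing onto a neighbourhood of the diagonal. Its adjoint identifies $\pi_0(P^{-T})$ with the stable cohomotopy group $\pi^0(P_+)$. Under this identification $\rho_P$ corresponds to $1$. Indeed, embed $P$ in $\R^r$. Then $e_P$ sends a normal vector $v$ at $x$ and a point $y\in P$ to $x+v-y$, taken in a small ball modulo its boundary. Its composite with the Pontryagin--Thom collapse is $(z,y)\mapsto z-y$, which is homotopic to the projection $S^r\wedge P_+\to S^r$.

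The diagram \eqref{diagram} is strictly functorial in $P$ for holomorphic open embeddings. This functoriality is continuous, since locally uniform convergence of holomorphic maps implies convergence of their derivatives. Substituting $P=\Phi(U)$, we obtain a diagram of local functors of $U$ whose left column is constant.

By \eqref{transport}, the diagrams for $M$ and $M'$ are equivalent relative to the left column. The equivalence is $h$ on $M$, and it is $h\times h$ on $M\times M$ because it commutes with $p_1$ and $p_2$. So $h$ is covered by an isomorphism of complex tangent bundles, and
\[
e_{M'}\circ(h^{-T}\wedge h_+)\simeq e_M .
\]
Let $u\in\pi^0(M'_+)$ correspond to $h^{-T}_*\rho_M$. The last formula says that $h^*u=1$. Since $h$ is an equivalence, $u=1$. Therefore $h^{-T}_*\rho_M=\rho_{M'}$.
\end{proof}

The bundle isomorphism in Claim G is complex linear, so it respects the Thom classes. Hence $h$ has degree one. By the Pontryagin--Thom construction, Claim G says that the normal map $h:M\to M'$ is normally bordant to the identity of $M'$. That is, its normal invariant in $[M',G/O]$ is trivial, where $G/O$ is the usual classifying space of smooth surgery.

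Finally, let $X$ be simply connected and $n\ge2$. By Lemma \ref{H2}, $M$ and $M'$ are simply connected, and their real dimension is $4n\ge8$. The normal bordism has odd dimension, and $L_{4n+1}(\Z)=0$. So it can be surgered, relative to its boundary, to an $h$-cobordism. By the $h$-cobordism theorem, $h$ is homotopic to a diffeomorphism. This is the uniqueness theorem of Browder and Novikov \cite[II.3]{Bro}.
\end{proof}

\begin{remark}
The equivalence \eqref{transport} applies to every local functor. It therefore covers all nested Hilbert schemes. It also covers the closed subsets of $Z^n$ on which the socle of $\mathcal O_{\xi,p}$ has dimension at least $i$; by \cite{Song}, these are the loci of multiplicity at least $\binom{i+1}{2}$. All these spaces, and the natural maps between them, are determined up to homotopy by the topological manifold $X$ and the class $j_X$. We do not claim that $Z^n(X)$ and $Z^n(Y)$ are homeomorphic.
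\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
Dolgachev surfaces are simply connected with $p_g=0$ and $K^2=0$. The Barlow surface is simply connected and of general type, with $p_g=0$ and $K^2=1$ \cite{Bar}. So all the surfaces in the statement have $c_1^2=-1$, $c_2=13$ and $d=1$, and Theorem \ref{main} applies. Dolgachev surfaces blown up at one point have infinitely many diffeomorphism types by \cite{FM}. Finally,
\[
H^0\big(\Hilb{n}{Y},kK_{\Hilb{n}{Y}}\big)=\Sym^nH^0(Y,kK_Y)\qquad(k\ge1),
\]
so $\Hilb{n}{Y}$ is of general type when $Y$ is.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ati} M. F. Atiyah, \emph{Thom complexes}, Proc. London Math. Soc. (3) \textbf{11} (1961), 291--310.

\bibitem{AF} D. Ayala and J. Francis, \emph{Factorization homology of topological manifolds}, J. Topol. \textbf{8} (2015), 1045--1084.

\bibitem{Bar} R. Barlow, \emph{A simply connected surface of general type with $p_g=0$}, Invent. Math. \textbf{79} (1985), 293--301.

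\bibitem{Bea} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem{Bog} F. A. Bogomolov, \emph{On the cohomology ring of a simple hyperk\"ahler manifold (on the results of Verbitsky)}, Geom. Funct. Anal. \textbf{6} (1996), 612--618.

\bibitem{Bro} W. Browder, \emph{Surgery on simply-connected manifolds}, Springer, 1972.

\bibitem{Che} J. Cheah, \emph{Cellular decompositions for nested Hilbert schemes of points}, Pacific J. Math. \textbf{183} (1998), 39--90.

\bibitem{CLO} F. Connolly, H. V. L\^e and K. Ono, \emph{Almost complex structures which are compatible with K\"ahler or symplectic structures}, Ann. Global Anal. Geom. \textbf{15} (1997), 325--334.

\bibitem{Don} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and $4$-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

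\bibitem{EGL} G. Ellingsrud, L. G\"ottsche and M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001), 81--100.

\bibitem{Fog} J. Fogarty, \emph{Algebraic families on an algebraic surface}, Amer. J. Math. \textbf{90} (1968), 511--521.

\bibitem{FQ} M. H. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem{FM} R. Friedman and J. W. Morgan, \emph{On the diffeomorphism types of certain algebraic surfaces I, II}, J. Differential Geom. \textbf{27} (1988), 297--369 and 371--398.

\bibitem{GS} R. E. Gompf and A. I. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem{Got} L. G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. \textbf{286} (1990), 193--207.

\bibitem{Gri} J. Grivaux, \emph{Topological properties of Hilbert schemes of almost-complex four-manifolds II}, Geom. Topol. \textbf{15} (2011), 261--330.

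\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton University Press, 1977.

\bibitem{Kis} J. M. Kister, \emph{Microbundles are fibre bundles}, Ann. of Math. (2) \textbf{80} (1964), 190--199.

\bibitem{KK} B. Knudsen and A. Kupers, \emph{Embedding calculus and smooth structures}, Geom. Topol. \textbf{28} (2024); arXiv:2006.03109.

\bibitem{KrK} M. Krannich and A. Kupers, \emph{$\infty$-operadic foundations for embedding calculus}, preprint, 2024.

\bibitem{Lehn} M. Lehn, \emph{Chern classes of tautological sheaves on Hilbert schemes of points on surfaces}, Invent. Math. \textbf{136} (1999), 157--207.

\bibitem{LQW} W.-P. Li, Z. Qin and W. Wang, \emph{Vertex algebras and the cohomology ring structure of Hilbert schemes of points on surfaces}, Math. Ann. \textbf{324} (2002), 105--133.

\bibitem{Lur} J. Lurie, \emph{Higher algebra}, 2017.

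\bibitem{OP} K. Oguiso and T. Peternell, \emph{On the homeomorphism type of smooth projective fourfolds}, arXiv:1707.05657.

\bibitem{Song} L. Song, \emph{On the universal family of Hilbert schemes of points on a surface}, J. Algebra \textbf{456} (2016), 348--354.

\bibitem{Voi} C. Voisin, \emph{On the Hilbert scheme of points of an almost complex fourfold}, Ann. Inst. Fourier \textbf{50} (2000), 689--722.

\bibitem{Wall} C. T. C. Wall, \emph{On the orthogonal groups of unimodular quadratic forms}, Math. Ann. \textbf{147} (1962), 328--338.

\end{thebibliography}
\end{document}
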